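\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\MMSE}{\mathrm{MMSE}}
\newcommand{\Corr}{\mathrm{Corr}}
\DeclareMathOperator{\tr}{tr}

\title{A low-degree I--MMSE relation\\ for Gaussian additive models with arbitrary prior}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In a Gaussian additive model, low-degree lower bounds for \emph{detection} follow from one formula in the overlap of two draws from the prior. Tight lower bounds for \emph{estimation} have required a separate combinatorial argument for each model. We prove a formula for low-degree estimation that holds for every prior.

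Suppose that the degree-$D$ likelihood ratio has squared norm $e^A$, with $A\le cD$, at a slightly larger signal-to-noise ratio. We show that, for every degree $d$ between $C(A+1)$ and $cD$, the degree-$d$ MMSE satisfies the I--MMSE relation with the truncated likelihood ratio in place of the true one. The relation holds up to an exponentially small error and a factor $1-\eps$ in the signal-to-noise ratio.

It follows that a Franz--Parisi type condition on overlap moments implies low-degree hardness of estimation, with no assumption on cumulants and no logarithmic loss. For priors that are uniform on a group orbit, an explicit algorithm matches this bound up to absolute constants. As applications, we extend the estimation lower bound for tensor PCA with a general prior to nearly linear degree, answering a question of Fu and Sohn (2026). For sparse tensor PCA and planted dense subhypergraph, we obtain a degree--signal tradeoff that reaches the statistical scale. The main step is to show that the truncated likelihood ratio is exponentially close to a probability density.
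\end{abstract}

\section{Introduction}

Many estimation problems have a range of signal strengths in which exhaustive search finds the signal but no fast algorithm is known to do so. A large family of examples is given by the \emph{Gaussian additive model}. A signal $X\in\R^N$ is drawn from a known prior $\mu$, and one observes $\sqrt t\,X+W$, where $W$ is a standard Gaussian vector and $t$ is the signal-to-noise ratio (SNR). We will keep the following cases in mind.

\begin{itemize}
\item \textbf{Tensor PCA}: the observation is $\lambda\theta^{\otimes r}+W$ for a random $\theta\in\R^n$.
\item \textbf{Sparse tensor PCA}: the same model with i.i.d.\ $\mathrm{Ber}(\rho)$ coordinates $\theta_i$. Its analog with binary observations is the planted dense subhypergraph model.
\item \textbf{Transitive priors}: $\mu$ is invariant under a group of orthogonal maps that acts transitively on its support. An example is a uniformly random relabeling of any fixed weighted graph or hypergraph.
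\end{itemize}

Much of the evidence for hardness in such models consists of lower bounds against low-degree polynomials. For detection, these reduce to computing moments of the \emph{overlap} $R=\ip{X}{X'}$ of two independent draws from $\mu$~\cite{KWB}. For estimation, one bounds cumulants~\cite{SW22}, builds a dual certificate~\cite{SW25}, or finds an almost orthonormal basis~\cite{CGGV}. These methods have located many thresholds, most recently in the tensor and hypergraph models of Fu and Sohn~\cite{FS} and in the spiked Wigner model~\cite{FJSW}. Each application needs its own combinatorics, which usually relies on independent coordinates and often restricts the degree. This paper concerns the following question.
\begin{quote}
\emph{Is there a single formula, valid for every prior, that gives the limits of low-degree estimation?}
\end{quote}

\subsection{Low-degree estimation framework}

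Throughout, $\mu$ has finite moments of all orders. It is convenient to write the observation at SNR $t$ as
\[
Y_t=tX+B_t,
\]
where $B$ is a standard Brownian motion in $\R^N$, independent of $X$. Following Schramm and Wein~\cite{SW22}, let $\MMSE_{\le d}(t)$ be the least value of $\E\|X-f(Y_t)\|^2$ over vectors $f$ of polynomials of degree at most $d$. We work with the \emph{gain}
\begin{equation}\label{eq:gain}
G_d(t):=\E\|X\|^2-\MMSE_{\le d}(t)=\sup_{\deg f\le d}\E\big[2\ip{X}{f(Y_t)}-\|f(Y_t)\|^2\big].
\end{equation}
Optimizing the scale of $f$ shows that $G_d(t)/\E\|X\|^2$ is the squared degree-$d$ correlation. By the usual heuristic, degree $d$ corresponds to running time $\exp(\widetilde O(d))$. The survey~\cite{Wein} discusses the scope and the known failures of this heuristic.

Let $Q_t$ be the law of $B_t$. The \emph{truncated likelihood ratio} $\ell_t$ is the unique polynomial of degree at most $D$ such that
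\begin{equation}\label{eq:ell}
\E[\ell_t(B_t)h(B_t)]=\E[h(Y_t)]\qquad\text{whenever }\deg h\le D.
\end{equation}
Its norm is given by the overlap formula of~\cite{KWB}:
\begin{equation}\label{eq:A}
A_D(t):=\log\E[\ell_t(B_t)^2]=\log\sum_{k=0}^Da_kt^k,\qquad a_k:=\frac{\E[R^k]}{k!}\ge0.
\end{equation}
With $x^\pm=\max(\pm x,0)$, we also define the \emph{truncated relative entropy}
\[
I_D(t):=\E\big[\ell_t^+(B_t)\log\ell_t^+(B_t)\big].
\]

\subsection{Our contributions}

The classical I--MMSE relation~\cite{GSV} says that the gain of the Bayes estimator, integrated over $[0,t]$, is twice the relative entropy of the law of $Y_t$ with respect to $Q_t$. Our main result is that the same relation survives truncation on both sides.

\begin{theorem}[Informal; see Theorem~\ref{thm:main}]
Fix $\eps>0$ and any prior, and suppose $A:=A_D((1+\eps)t)\le cD$. Then, for all degrees $C(A+1)\le d\le cD$ and up to an error $e^{-cd}$,
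\[
I_D((1-\eps)t)\ \le\ \frac12\int_0^tG_d(s)\,ds\ \le\ I_D(t)\ \le\ A_D(t).
\]
The constants depend only on $\eps$.
\end{theorem}

The hypothesis allows the likelihood ratio to be exponentially large, so the theorem also applies where detection is easy and estimation is hard. The last inequality reduces lower bounds for estimation to overlap moments. Write $q_D:=(\E|R|^D)^{1/D}$.

\begin{theorem}[Informal; see Corollary~\ref{cor:FP} and Theorem~\ref{thm:alg}]
Up to absolute constants:
\begin{itemize}
\item[(a)] For every prior, if $t\lesssim D/q_D$, then polynomials of degree $D$ have gain $\lesssim q_D$.
\item[(b)] For every transitive prior, if $t\gtrsim D/q_D$, then an explicit algorithm with running time $N^{O(D)}$ has gain $\gtrsim q_D$.
\end{itemize}
\end{theorem}

For tensor PCA and sparse tensor PCA, the overlap is a power of a sum of independent variables. Elementary moment bounds for that sum then give the lower bounds in Corollaries~\ref{cor:tensor} and~\ref{cor:sparse}.

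\section{Main results}

\subsection{Arbitrary priors}

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$ there is $c=c(\eps)\in(0,1)$ such that the following holds for every dimension $N$, prior $\mu$, SNR $t>0$ and integer $D\ge1/c$. Suppose that
\[
A:=A_D((1+\eps)t)\le cD.
\]
\begin{itemize}
\item[(a)] For every $d\le cD$,
\[
\frac12\int_0^tG_d(s)\,ds\le\min\{I_D(t),A_D(t)\}+e^{-cD}.
\]
\item[(b)] For every integer $d$ with $(A+1)/c\le d\le cD$,
\[
\frac12\int_0^tG_d(s)\,ds\ge I_D((1-\eps)t)-e^{-cd}.
\]
\end{itemize}
\end{theorem}

Both parts rest on the following structural result.

\begin{theorem}\label{thm:twin}
For every $\eps\in(0,1)$ there is $c_0=c_0(\eps)\in(0,1)$ with the following property. If $D\ge1/c_0$ and $A_D((1+\eps)t)\le c_0D$, then there is a probability density $\nu$ with respect to $Q_t$ such that
\[
\|\nu-\ell_t\|_{L^2(Q_t)}\le e^{-c_0D}
\qquad\text{and}\qquad
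\E[\nu(B_t)h(B_t)]=\E[h(Y_t)]\quad\text{whenever }\deg h\le c_0D.
\]
\end{theorem}

\paragraph{Discussion}
In a hard phase, the law of $Y_t$ may be nearly singular with respect to $Q_t$. Theorem~\ref{thm:twin} says that it nevertheless has exactly the same low-order moments as a law whose density has squared norm about $e^{A_D(t)}$. Treating $\ell_t$ as if it were a density is the idea behind pseudo-calibration~\cite{BHKKMP}.

Combining the two parts of Theorem~\ref{thm:main} gives, for $d$ as in (b),
\[
\int_0^{(1-\eps)t}G_{cD}(s)\,ds\le\int_0^tG_d(s)\,ds+4e^{-cd}.
\]
Thus a slight increase in SNR is worth as much as raising the degree from $O(A+1)$ to $cD$.

The factor $1+\eps$ in the hypothesis cannot be replaced by $1-\eps$. Take the spiked Wigner model $X=\theta\theta^\top/\sqrt{2n}$ with Rademacher $\theta$. Then $a_k\le1$, so $A_D(t)\le-\log(1-t)$ for all $t<1$ and all $D$. On the other hand, degree $O(\log n)$ achieves gain $\Omega(n)$ for every $t>1$~\cite{SW25,FJSW}.

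Li~\cite{Li}, building on Ding, Hua, Slot and Steurer~\cite{DHSS}, derives hardness of recovery from mild bounds on the low-degree likelihood ratio. That work also suggests that recovery requires exponential growth of this ratio. Its conclusions are conditional on the low-degree conjecture, and it does not bound $\MMSE_{\le d}$. Hsieh et al.~\cite{HKKLMT} obtain unconditional consequences of such bounds for certain classes of tests. For the spiked Wigner model with i.i.d.\ coordinates, the leading order of the low-degree MMSE is determined in~\cite{MW,FJSW}. Those results also cover regimes where the hypothesis of Theorem~\ref{thm:main} fails.

\subsection{The Franz--Parisi criterion and a matching algorithm}

\begin{corollary}\label{cor:FP}
The following hold for every prior.
\begin{itemize}
\item[(a)] For $\eps\in(0,1)$ there is $c=c(\eps)>0$ such that, if $D\ge1/c$ and $A:=A_D((1+\eps)t)\le cD$, then
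\[
G_{cD}(t)\le\frac{4(A+e^{-cD})}{\eps t}.
\]
\item[(b)] There is an absolute integer constant $C_0$ such that, for every integer $D\ge1$,
\[
t\,q_{C_0D}\le D\quad\Longrightarrow\quad G_D(t)\le C_0\,q_{C_0D}.
\]
\end{itemize}
\end{corollary}

\begin{theorem}\label{thm:alg}
Let $\mu$ be transitive, $D\ge1$ and $t>0$. There is a randomized estimator $\widehat X$ based on $Y_{2t}$ with
\[
\E\|X\|^2-\E\|X-\widehat X\|^2\ge\frac{A_D(t)}{t}.
\]
It adds noise to the observation and then evaluates a ratio of polynomials of degree at most $2D$. Given the moments of $\mu$ up to order $D$, it uses $(N+1)^{O(D)}$ arithmetic operations. In particular, for even $D$, gain $q_D/e$ is achievable at every SNR $t$ with $t\,q_D\ge2eD$.
\end{theorem}

\paragraph{Discussion}
The norm $q_D$ plays the role of the overlap level that is exceeded with probability $e^{-D}$. In the annealed Franz--Parisi potential, this level has energy $tq_D$ and entropic cost $D$. So Corollary~\ref{cor:FP}-(b) says that polynomials cannot get far past a level at which entropy beats energy.

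Bandeira et al.~\cite{BEHSWZ} related this potential to low-degree detection. The closest earlier work on estimation is that of Tsirkas, Wang and Zadik~\cite{TWZ}, who use overlap quantiles and the slope of the potential. Their lower bound requires nonnegative low-order cumulants and regularity of the overlap distribution, and it loses polylogarithmic factors. Their converse, which uses polynomial estimators, loses a power of $D$ in the correlation. Our formulation uses moments in place of quantiles and loses only absolute constants.

The estimator in Theorem~\ref{thm:alg} is a rational function and not a polynomial. Its guaranteed gain may also be far below $\E\|X\|^2$. The factor $2$ in the SNR is optimal. To see this, let $X$ be a uniformly random standard basis vector, $t=(1+\eps)\log N$ and $D=\lceil10\log N\rceil$. Then $A_D(t)/t\ge\eps/(1+\eps)-o(1)$, whereas even the Bayes estimator has gain $o(1)$ at SNR $(2-\eps)\log N$.

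\subsection{Tensor PCA with general prior}

In the applications, $Y=\lambda\theta^{\otimes r}+W$ with $r\ge2$ fixed. For an estimand $\xi=\xi(\theta)$, let $G_D[\xi]$ be the gain~\eqref{eq:gain} for estimating $\xi$ from $Y$. For scalar $\xi$, put $\Corr_{\le D}^2=G_D[\xi]/\E[\xi^2]$.

\begin{corollary}\label{cor:tensor}
Fix $m\ge2$. Let $\theta\in\R^n$ be a random vector such that $\|\ip{\theta}{\theta'}\|_{L^p}\le K\sqrt{np}$ for all $1\le p\le\bar p$, where $\theta'$ is an independent copy. There is $C=C(r,m,K)$ such that
\[
1\le D\le\bar p/C\quad\text{and}\quad\lambda n^{r/4}D^{(r-2)/4}\le1/C
\quad\Longrightarrow\quad
G_D[\theta^{\otimes m}]\le Cn^{m/2}D^{(m-2)/2}.
\]
Now suppose the coordinates are i.i.d.\ from a fixed law $\pi$ with mean $0$ and variance $1$, and let $C$ depend on $r,m,\pi$. Under the same condition on $\lambda$, the estimand $\theta_1\cdots\theta_m$ satisfies $\Corr^2_{\le D}\le Cn^{-m/2}D^{(m-2)/2}$ in each of the following cases:
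\begin{itemize}
\item[(i)] $\pi$ is sub-Gaussian and $D\le n/C$;
\item[(ii)] $\E|\pi|^p\le(K_0p)^{\kappa p}$ for all $p\ge1$, and $D\le n/(C(\log n)^{4\kappa})$.
\end{itemize}
\end{corollary}

\paragraph{Discussion}
Fu and Sohn~\cite{FS} prove this tradeoff for the priors in (ii) under a second condition linking $\lambda$ and $D$. At the critical scale and for the Gaussian prior, that condition requires $D\lesssim n^{r/(11r+2)}$. They ask for the largest exponent $\delta$ such that the bound extends to $D=n^\delta$. Corollary~\ref{cor:tensor} gives every $\delta<1$, and at $D\asymp n$ the tradeoff meets the statistical scale $\lambda\asymp n^{-(r-1)/2}$. For the spherical prior and odd $r$, degree $O(\sqrt n)$ was reached in~\cite{KMW}. Our correlation bound agrees with that of~\cite{FS} for $m=2$. For $m\ge3$ it has an additional power of $D$, but still tends to zero.

\subsection{Sparse tensor PCA and planted dense subhypergraph}

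Let $\theta$ have i.i.d.\ $\mathrm{Ber}(\rho)$ coordinates with $\rho>0$. In the planted dense subhypergraph model, given $\theta$, each $r$-subset $e\subseteq[n]$ is independently an edge with probability $p_0+(p_1-p_0)\prod_{i\in e}\theta_i$. For that model we assume $0<p_0<p_1\le1-p_0$ and set $\lambda=(p_1-p_0)/\sqrt{p_0(1-p_0)}$.

\begin{corollary}\label{cor:sparse}
Let $b_D=D/\log\big(1+D/(n\rho^2)\big)$. There is $C=C(r)$ such that, in both sparse tensor PCA and the planted dense subhypergraph model, the estimand $\theta_1$ satisfies, for every integer $D\ge1$,
\[
\lambda^2b_D^{\,r}\le D/C\quad\Longrightarrow\quad\Corr_{\le D}^2\le\frac{Cb_D}{n\rho}.
\]
\end{corollary}

\paragraph{Discussion}
When $n\rho^2\ge1$, the choice $D=\lceil n\rho^2\rceil$ gives $\Corr^2_{\le D}=O(\rho)$ for $\lambda^2(n\rho^2)^{r-1}\le1/C$. This is the threshold of~\cite{FS} up to a constant. For larger $D$, our condition reads
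\[
\lambda^2D^{r-1}\lesssim\log^r\big(1+D/(n\rho^2)\big),
\]
whereas~\cite{FS} requires $\lambda^2D^{r-1}\lesssim1$. If $\rho\to0$, the conclusion is $\Corr_{\le D}=o(1)$ for all $D=o(n\rho\log(1/\rho))$. At $D\asymp n\rho\log(1/\rho)$ the condition becomes $\lambda^2\lesssim\log(1/\rho)/(n\rho)^{r-1}$, which is the order of the statistical threshold for sparse tensor PCA~\cite{NZ}.

Two results of~\cite{FS} do not follow from Corollary~\ref{cor:sparse}: the sharp constant $e/(r-2)!$, and the lower bound for small planted sets obtained by conditioning on the noise.

\section{Proof techniques}

\noindent\textbf{Step 1: Replace the model by one with the same moments.}
Gaussian integration by parts expresses $G_d(t)$ through the moments of $Y_t$ alone. If $\nu Q_t$ has the same low-order moments as $Y_t$, then the gain is at most the relative Fisher information of $\nu$. The integral of the Fisher information is twice the entropy of $\nu$. Conversely, the score $\nabla\log\nu$, after a little smoothing, is well approximated by polynomials, and these supply matching estimators.

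\medskip
\noindent\textbf{Step 2: Show that $\ell_t$ is almost nonnegative.}
The natural candidate for $\nu$ is $\ell_t$, which may take negative values. A polynomial of degree $d$ can be $e^{O(d)}$ times larger under $Q_t$ than under the planted law. To reach $d\asymp D$ we therefore need the negative part of $\ell_t$ to be of size $e^{-\Omega(D)}$.

We follow the matrix $K$ of derivatives $\partial^{\alpha+\beta}\ell_t(B_t)$ as $t$ grows. It is a truncated version of the posterior moment matrix in stochastic localization~\cite{Eldan}. At $t=0$ it is nearly positive semidefinite, because it is made of moments of $\mu$. The key observation is that each derivative $\partial_iK$ equals $K$ multiplied on the left by a shift operator. So the noise moves an eigenvalue at a rate proportional to the eigenvalue itself. After a suitable rescaling, the negative part of $K$ does not grow in mean square, whatever the dimension.

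\medskip
\noindent\textbf{Step 3: Correct the moments.}
We remove the negative part of $\ell_t$ and restore the moments by duality, using reverse hypercontractivity. Similar corrections are common in statistical query lower bounds~\cite{DKS}.

\medskip
We use the following published results. Norms in (i)--(iii) refer to the standard Gaussian measure in any dimension. For a polynomial $h$ with Hermite decomposition $\sum_kh_k$ by degree, put $T_zh=\sum_kz^kh_k$. For real $z\in(0,1)$ this is the Ornstein--Uhlenbeck operator.

\begin{fact}\label{fact}
\begin{itemize}
\item[(i)] If $\deg h\le d$, then $\|h\|_4\le3^{d/2}\|h\|_2$~\cite{Janson}. By H\"older's inequality, $\|h\|_2\le3^d\|h\|_1$.
\item[(ii)] If $U,V$ are standard Gaussian vectors with correlation $\varrho\in(0,1)$ and $F,H\ge0$, then $\E[F(U)H(V)]\ge\|F\|_{1-\varrho}\|H\|_{1-\varrho}$~\cite{Borell}.
\item[(iii)] If $z$ lies in the lens $\Omega=\{z\in\mathbb C:|z\pm i/\sqrt3|<2/\sqrt3\}$, then $\|T_zh\|_4\le\|h\|_4$~\cite{Weissler,Epperson}.
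\item[(iv)] If $\varphi\in C^2(\R)$, then $K\mapsto\tr\varphi(K)$ is $C^2$ on symmetric matrices, with gradient $\varphi'(K)$. Let $(\sigma_j,v_j)$ be orthonormal eigenpairs of $K$. The second derivative in a symmetric direction $E$ is $\sum_{j,k}\omega_{jk}\ip{v_k}{Ev_j}^2$, where $\omega_{jk}$ is the divided difference of $\varphi'$ at $\sigma_j,\sigma_k$~\cite[Section V.3]{Bhatia}.
\end{itemize}
\end{fact}

\noindent\textbf{Notations.}
The letters $\alpha,\beta,\gamma$ denote multi-indices in $\mathbb N^N$. For a symmetric matrix, $K=K^+-K^-$ is its decomposition into positive and negative parts. The Frobenius norm $\|K^-\|_F$ is the distance from $K$ to the positive semidefinite (PSD) cone. For $0<s\le t$,
\begin{equation}\label{eq:degrade}
(X,Y_s)\ \overset{d}{=}\ \Big(X,\ \tfrac st\,Y_t+\sqrt{s(1-s/t)}\,W\Big),
\end{equation}
with $W$ an independent standard Gaussian. The same map gives the conditional law of $B_s$ given $B_t$. Averaging an estimator over $W$ preserves its degree, so $G_d$ is nondecreasing by Jensen's inequality.

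\subsection*{Organization}
Section~\ref{sec:pos} carries out Step 2. Section~\ref{sec:lower} proves Theorem~\ref{thm:twin}, Theorem~\ref{thm:main}-(a) and Corollary~\ref{cor:FP}. Section~\ref{sec:apps} treats the tensor and hypergraph models. Section~\ref{sec:upper} constructs the estimators for Theorems~\ref{thm:main}-(b) and~\ref{thm:alg}.

\section{Near positivity of the truncated likelihood ratio}\label{sec:pos}

The goal of this section is the following estimate.

\begin{proposition}\label{prop:pos}
For every $\delta\in(0,1)$ there is $b=b(\delta)>0$ such that, for every prior, every $D\ge1$ and every $t\le1-\delta$,
\[
\E\big[\ell_t^-(B_t)^2\big]\le4e^{A_D(1)-bD}.
\]
\end{proposition}

\subsection{The moment matrix}

Let $H^t_\alpha=e^{-t\Delta/2}y^\alpha$ be the Hermite polynomials of variance $t$. They are orthogonal in $L^2(Q_t)$, with squared norms $\alpha!\,t^{|\alpha|}$. They satisfy $\E[H^t_\alpha h](B_t)=t^{|\alpha|}\E[\partial^\alpha h(B_t)]$ for polynomials $h$. Taylor's formula then shows that~\eqref{eq:ell} is solved by
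\begin{equation}\label{eq:hermite}
\ell_t=\sum_{|\alpha|\le D}\frac{\E[X^\alpha]}{\alpha!}H^t_\alpha.
\end{equation}
This formula also defines $\ell_0$. Note that $\partial_t\ell_t=-\frac12\Delta\ell_t$, so $\ell_t(B_t)$ is a martingale. Note also that $a_k=\sum_{|\alpha|=k}(\E X^\alpha)^2/\alpha!$, which gives~\eqref{eq:A}.

For $t\ge0$, $s>0$ and $y\in\R^N$, define the symmetric matrix
\[
K(t,s,y)_{\alpha\beta}=\frac{s^{(|\alpha|+|\beta|)/2}}{\sqrt{\alpha!\,\beta!}}\,\partial^{\alpha+\beta}\ell_t(y),\qquad|\alpha|,|\beta|\le D,
\]
and put
\[
\cE(t,s)=\E\|K(t,s,B_t)^-\|_F^2.
\]
Since $K_{00}=\ell_t(y)$ and $K_{00}\ge-(K^-)_{00}$, we have
\begin{equation}\label{eq:scalar}
\E[\ell_t^-(B_t)^2]\le\cE(t,s)\qquad\text{for every }s>0.
\end{equation}

\begin{lemma}\label{lem:tail}
For every integer $j\ge-1$,
\[
\E\sum_{|\alpha|+|\beta|>j}K(t,s,B_t)_{\alpha\beta}^2\le\sum_{j<k\le D}a_k(t+2s)^k.
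\]
Moreover, $\cE(0,s)\le\sum_{D/2<k\le D}a_k(2s)^k$.
\end{lemma}

\begin{proof}
By~\eqref{eq:hermite},
\[
\E[\partial^\gamma\ell_t(B_t)^2]=\sum_{|\alpha|\le D-|\gamma|}\frac{t^{|\alpha|}(\E X^{\alpha+\gamma})^2}{\alpha!}.
\]
Using $\sum_{\alpha+\beta=\gamma}1/(\alpha!\beta!)=2^{|\gamma|}/\gamma!$ and then Vandermonde's identity, we get
\[
\E\sum_{|\alpha|+|\beta|=i}K_{\alpha\beta}^2=(2s)^i\sum_{|\gamma|=i}\frac{\E[\partial^\gamma\ell_t(B_t)^2]}{\gamma!}=(2s)^i\sum_{k=i}^D\binom kit^{k-i}a_k.
\]
Summing over $i>j$ proves the first claim.

The block of $K(0,s,0)$ with $|\alpha|,|\beta|\le D/2$ equals $\E[vv^\top]$, where $v_\alpha=s^{|\alpha|/2}X^\alpha/\sqrt{\alpha!}$. It is therefore PSD. Every entry outside this block has $|\alpha|+|\beta|>D/2$, so the second claim follows from the first.
\end{proof}

\subsection{Propagating positivity}

The next lemma trades the scale $s$ for time.

\begin{lemma}\label{lem:flow}
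For $t\ge0$ and $0\le h<s$, we have $\cE(t+h,s-h)\le\cE(t,s)$.
\end{lemma}

\begin{proof}
Let $\cN$ be the diagonal matrix with entries $|\alpha|$. For $i\in[N]$, define the shift $S_i$ by
\[
(S_iv)_\alpha=\sqrt{\alpha_i+1}\,v_{\alpha+e_i},
\]
where $v_\beta=0$ for $|\beta|>D$. Then $\sum_iS_i^\top S_i=\cN$. Since derivatives of $\ell_t$ of order above $D$ vanish, the definition of $K$ gives
\begin{equation}\label{eq:derivs}
\partial_{y_i}K=\frac{S_iK}{\sqrt s},\qquad\partial_sK=\frac{\cN K+K\cN}{2s},\qquad\Big(\partial_t+\frac12\Delta_y\Big)K=0.
\end{equation}

Fix $p\in(2,3)$ with $(p-1)h<s$. Let $\varphi(x)=(x^-)^p$, which is $C^2$, and define
\[
F(u,y)=\tr\varphi\big(K(t+u,\,s_u,\,y)\big),\qquad s_u=s-(p-1)u,\qquad0\le u\le h.
\]
We claim that $(\partial_u+\frac12\Delta_y)F\le0$.

Fix $(u,y)$, and let $(\sigma_j,v_j)$ be orthonormal eigenpairs of the matrix $K$ at this point. Put $n_j=\ip{v_j}{\cN v_j}$. By Fact~\ref{fact}-(iv) and~\eqref{eq:derivs},
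\begin{equation}\label{eq:generator}
\Big(\partial_u+\frac12\Delta_y\Big)F=-\frac{p-1}{s_u}\sum_j\sigma_j\varphi'(\sigma_j)n_j+\frac12\sum_i\sum_{j,k}\omega_{jk}\ip{v_k}{(\partial_{y_i}K)v_j}^2.
\end{equation}
The function $\varphi''$ is nonnegative and monotone, so $\omega_{jk}\le\varphi''(\sigma_j)+\varphi''(\sigma_k)$. Each $\partial_{y_i}K$ is symmetric. Hence the last term of~\eqref{eq:generator} is at most
\[
\sum_j\varphi''(\sigma_j)\sum_i\|(\partial_{y_i}K)v_j\|^2
=\frac1{s_u}\sum_j\varphi''(\sigma_j)\sum_i\|S_iKv_j\|^2
=\frac1{s_u}\sum_j\sigma_j^2\varphi''(\sigma_j)n_j.
\]
Finally, $x^2\varphi''(x)=(p-1)x\varphi'(x)$ for all $x$. This proves the claim.

The function $F$ and the derivatives above grow at most polynomially in $y$. It\^o's formula therefore gives $\E F(h,B_{t+h})\le\E F(0,B_t)$. Letting $p\downarrow2$ and using dominated convergence proves the lemma.
\end{proof}

Lemmas~\ref{lem:tail} and~\ref{lem:flow} already prove Proposition~\ref{prop:pos} for $t$ bounded away from $1/2$ from below. To reach times close to $1$, we periodically restore the scale $s$.

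\begin{lemma}\label{lem:reset}
For $0<s\le s'$ and every integer $j\ge0$,
\[
\cE(t,s')\le(s'/s)^{2j}\,\cE(t,s)+\sum_{j<k\le D}a_k(t+2s')^k.
\]
\end{lemma}

\begin{proof}
Write $K=K(t,s,B_t)$ and $K'=K(t,s',B_t)$. Let $V$ be diagonal, with entries $(s'/s)^{|\alpha|/2}\one\{|\alpha|\le j\}$. Then $VKV$ is the block of $K'$ with $|\alpha|,|\beta|\le j$, padded with zeros. The matrix $VK^+V$ is PSD and supported on this block. Therefore
\[
\|(K')^-\|_F^2\le\|K'-VK^+V\|_F^2\le\|VK^-V\|_F^2+\sum_{|\alpha|+|\beta|>j}(K'_{\alpha\beta})^2.
\]
Now use $\|VK^-V\|_F\le(s'/s)^j\|K^-\|_F$ and Lemma~\ref{lem:tail}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:pos}}

Let $A=A_D(1)$, so that $\sum_{k\le D}a_k=e^A$. Put $s=\delta/4$, $M=\lceil8/\delta\rceil$ and $h=t/M\le s/2$. For $0\le i\le M$, let
\[
x_i=e^{-A}\,\cE(ih,s).
\]
Since $ih+2s\le1-\delta/2$, Lemma~\ref{lem:tail} gives $x_i\le1$ for all $i$, and also $x_0\le2^{-D/2}$.

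Apply Lemma~\ref{lem:flow}, and then Lemma~\ref{lem:reset} with scales $s-h$ and $s$. This shows that, for $i<M$ and every integer $j\ge0$,
\[
x_{i+1}\le4^jx_i+(1-\delta/2)^{j+1}.
\]
Choose $j=\lfloor\frac13\log(1/x_i)\rfloor$, or let $j\to\infty$ if $x_i=0$. The two terms are then at most $x_i^{1/2}$ and $x_i^{\delta/6}$, so $x_{i+1}\le2x_i^{\delta/6}$. By induction, $x_M\le4x_0^{(\delta/6)^M}$. The proposition follows from~\eqref{eq:scalar}, with $b=\frac12(\delta/6)^M\log2$.\qed

\section{Moment matching and the lower bound}\label{sec:lower}

In this section, $C$ denotes a constant that depends only on $\eps$.

\subsection{Proof of Theorem~\ref{thm:twin}}

Replacing $X$ by $\sqrt T X$ and each time $s$ by $s/T$ only rescales the observation. So we may assume $(1+\eps)t=1$. Let $A=A_D(1)$, $t_1=(1+t)/2$ and $d=\lfloor c_0D\rfloor$. By Proposition~\ref{prop:pos}, there is $b=b(\eps)>0$ with
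\[
\eta:=\|\ell_{t_1}^-\|_{L^2(Q_{t_1})}\le2e^{(A-bD)/2}.
\]
Define $g_\pm(y)=\E[\ell_{t_1}^\pm(y+B_{t_1-t})]$. With norms taken under $Q_t$, we have
\[
\ell_t=g_+-g_-,\qquad\|g_-\|_2\le\eta,\qquad\|g_+\|_2\le e^{A/2}.
\]

We first show that
\begin{equation}\label{eq:normeq}
\int|h|\,g_+\,dQ_t\ge e^{-C(A+d)}\|h\|_2\qquad\text{whenever }\deg h\le d.
\end{equation}
The left side equals $\E[\ell^+_{t_1}(B_{t_1})\,|h(B_t)|]$. After normalization, $B_t$ and $B_{t_1}$ have correlation $\varrho=\sqrt{t/t_1}$, which depends only on $\eps$. By Fact~\ref{fact}-(ii), the left side is at least $\|\ell_{t_1}^+\|_{1-\varrho}\|h\|_{1-\varrho}$. H\"older's inequality gives, for any nonzero $F\in L^2$,
\[
\|F\|_{1-\varrho}\ge\|F\|_1\big(\|F\|_1/\|F\|_2\big)^{2\varrho/(1-\varrho)}.
\]
For $F=\ell_{t_1}^+$, we have $\|F\|_1\ge\E\ell_{t_1}(B_{t_1})=1$ and $\|F\|_2\le e^{A/2}$. For $F=h$, we have $\|h\|_1\ge3^{-d}\|h\|_2$ by Fact~\ref{fact}-(i). This proves~\eqref{eq:normeq}.

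Consider the linear functional $h\mapsto\int hg_-\,dQ_t$ on polynomials of degree at most $d$. By Cauchy--Schwarz and~\eqref{eq:normeq}, its norm with respect to $L^1(g_+Q_t)$ is at most $\zeta:=\eta e^{C(A+d)}$. By the Hahn--Banach theorem, there is a function $\psi$ with $|\psi|\le\zeta$ such that
\[
\int h\,\psi g_+\,dQ_t=\int h\,g_-\,dQ_t\qquad\text{whenever }\deg h\le d.
\]
Set $\nu=(1-\psi)g_+$. Then $\int h\nu\,dQ_t=\int h\ell_t\,dQ_t=\E h(Y_t)$ for all such $h$. In particular $\nu$ has mean one. Also,
\[
\|\nu-\ell_t\|_2=\|g_--\psi g_+\|_2\le\eta+\zeta e^{A/2}.
\]
Since $A,d\le c_0D$, for small enough $c_0$ the right side is at most $4e^{-bD/4}$. Since $D\ge1/c_0$, this is at most $e^{-c_0D}$ after decreasing $c_0$ again. In particular $\zeta\le1$, so $\nu\ge0$.\qed

\subsection{Proof of Theorem~\ref{thm:main}-(a)}\label{sec:proofa}

Take $c\le c_0/4$, and let $\nu$ be the density from Theorem~\ref{thm:twin}. For $s<t$, put $\nu_s(y)=\E[\nu(y+B_{t-s})]$, and let $\nu_t=\nu$. For $s<t$ the function $\nu_s$ is smooth and positive. The process $\nu_s(B_s)$ is a martingale bounded in $L^2$. Define
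\[
H(s)=\int\nu_s\log\nu_s\,dQ_s\ge0,\qquad J(s)=\int\frac{\|\nabla\nu_s\|^2}{\nu_s}\,dQ_s.
\]
It\^o's formula applied to $\nu_s\log\nu_s$ gives de Bruijn's identity
\begin{equation}\label{eq:bruijn}
H(s)=\frac12\int_0^sJ(u)\,du,\qquad0\le s\le t.
\end{equation}
For a vector field $f$, let
\[
\Gamma_s(f)=\int\big(2\ip{\nabla\nu_s}{f}-\nu_s\|f\|^2\big)\,dQ_s.
\]

\begin{lemma}\label{lem:transfer}
For $0<s<t$ and $d\le cD$, we have $G_d(s)=\sup_{\deg f\le d}\Gamma_s(f)\le J(s)$.
\end{lemma}

\begin{proof}
Let $\deg h\le c_0D$. The function $\tilde h(y)=\E\,h\big(\frac sty+\sqrt{s(1-s/t)}\,W\big)$ is a polynomial of no larger degree. By~\eqref{eq:degrade},
\[
\int h\nu_s\,dQ_s=\int\tilde h\nu\,dQ_t=\E\tilde h(Y_t)=\E h(Y_s).
\]
So the moments also match at time $s$.

Now let $\deg f\le d$, and put $h(y)=\ip y{f(y)}/s-\operatorname{div}f(y)$. Both $h$ and $\|f\|^2$ have degree at most $c_0D$. Gaussian integration by parts, first in $B_s$ given $X$ and then under $Q_s$, gives
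\[
\E\ip X{f(Y_s)}=\E h(Y_s)=\int h\nu_s\,dQ_s=\int\ip{\nabla\nu_s}f\,dQ_s.
\]
Hence the objective in~\eqref{eq:gain} equals $\Gamma_s(f)$. The bound by $J(s)$ follows by maximizing the integrand pointwise.
\end{proof}

By Lemma~\ref{lem:transfer} and~\eqref{eq:bruijn}, $\frac12\int_0^tG_d(s)\,ds\le H(t)$. Put $\eta=e^{-c_0D}$. Jensen's inequality gives
\[
H(t)\le\log\|\nu\|_2^2\le2\log\big(e^{A_D(t)/2}+\eta\big)\le A_D(t)+2\eta.
\]

It remains to compare $H$ with $I_D$. Since $|1+\log u|\le u^{-1/2}+u$, for all $x,y\ge0$ we have
\[
|x\log x-y\log y|\le2\sqrt{|x-y|}+\tfrac12|x-y|(x+y).
\]
For $s\le t$, the martingale property and $\nu_s\ge0$ give $\|\nu_s-\ell_s^+\|_2\le\|\nu_s-\ell_s\|_2\le\eta$. Therefore
\begin{equation}\label{eq:HI}
|H(s)-I_D(s)|\le2\sqrt\eta+\eta(e^{A/2}+1)\le4e^{-c_0D/2}\le\tfrac12e^{-cD}.
\end{equation}
The last step holds for small enough $c$, because $D\ge1/c$. It also shows $2\eta\le e^{-cD}$, which completes the proof of part (a).\qed

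\subsection{Proof of Corollary~\ref{cor:FP}}

For (a), apply Theorem~\ref{thm:main}-(a) at SNR $t'=(1+\eps/2)t$, with $\eps/3$ in place of $\eps$. This is allowed because $(1+\eps/3)t'\le(1+\eps)t$. Since $G_{cD}$ is nondecreasing,
\[
\frac{\eps t}2\,G_{cD}(t)\le\int_0^{t'}G_{cD}(s)\,ds\le2(A+e^{-cD}).
\]

For (b), let $c$ be the constant in (a) for $\eps=1/2$, and take an integer $C_0\ge\max(2/c,20)$. Write $q=q_{C_0D}$. If $q=0$, then $X=0$ almost surely and there is nothing to prove. Otherwise put $t'=D/q\ge t$. For $k\le C_0D$ we have $a_k\le q^k/k!$, so
\[
A_{C_0D}(3t'/2)\le3t'q/2=3D/2\le cC_0D.
\]
Part (a) gives $G_D(t)\le G_D(t')\le8(3D/2+1)/t'\le20q$.\qed

\section{Tensor and hypergraph models}\label{sec:apps}

To handle an estimand $\xi$ other than the signal, we append a weak copy of it to the signal. Consider the Gaussian additive model with signal $(\lambda\theta^{\otimes r},s\xi)$ at SNR $1$, and denote its gain by $\widetilde G_D$. Its observation contains $Y$, so
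\begin{equation}\label{eq:side}
s^2\,G_D[\xi]\le\widetilde G_D.
\end{equation}
Below we write $u=\ip\theta{\theta'}$.

\begin{proof}[Proof of Corollary~\ref{cor:tensor}]
Take $\xi=\theta^{\otimes m}$ and $s^2=n^{-m/2}D^{1-m/2}/C_1$. The overlap of the extended signal is $\lambda^2u^r+s^2u^m$. Let $c$ be the constant of Corollary~\ref{cor:FP}-(a) for $\eps=1/2$, and put $D'=\lceil1/c\rceil D$. If $C$ and $C_1$ are large enough, then $\max(r,m)D'\le\bar p$ and, for all $1\le k\le D'$,
\[
q_k\le\lambda^2(K^2nrk)^{r/2}+s^2(K^2nmk)^{m/2}\le\frac k{3e}.
\]
Since $k!\ge(k/e)^k$, this gives $a_k(3/2)^k\le2^{-k}$. Hence $A_{D'}(3/2)\le\log2\le cD'$. Corollary~\ref{cor:FP}-(a) yields $\widetilde G_D\le14$, and~\eqref{eq:side} proves the first claim.

The gain is a sum of nonnegative gains over the coordinates of the estimand. For an i.i.d.\ prior, symmetry therefore gives
\[
G_D[\theta_1\cdots\theta_m]\le\frac{G_D[\theta^{\otimes m}]}{n(n-1)\cdots(n-m+1)}.
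\]
In case (i), $u$ is a sum of $n$ independent centered subexponential variables. Bernstein's inequality gives $\|u\|_{L^p}\lesssim\sqrt{np}+p$, so we may take $\bar p=n$.

In case (ii), we may assume $n$ is large. Let $L=e(K_0p_*)^\kappa$ with $p_*=(4m+10)\log n$. Markov's inequality gives $\Pr(|\theta_i|>L)\le n^{-4m-10}$. Let $S$ be the event $\{\|\theta\|_\infty\le L\}$. Since $2\ip\xi f-\|f\|^2\le\|\xi\|^2$, the gain is at most the gain under the prior conditioned on $S$, plus $\E[\|\theta\|^{2m}\one_{S^c}]$. The latter term is $o(1)$ by Cauchy--Schwarz. Conditionally on $S$, the coordinates are i.i.d.\ and bounded by $L$, with mean $O(1/n)$ and second moment at most $2$. Bernstein's inequality now gives $\|u\|_{L^p}\lesssim\sqrt{np}+pL^2$, so we may take $\bar p=n/L^4$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sparse}]
We begin with sparse tensor PCA. Here $u$ is binomial with mean $w=n\rho^2$. For $v>0$ we have $u^p\le(p/(ev))^pe^{vu}$ and $\E e^{vu}\le\exp(w(e^v-1))$. The choice $v=\log(1+p/w)$ gives the known bound~\cite{Ahle}
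\[
\|u\|_{L^p}\le\frac p{\log(1+p/w)}.
\]
In particular, $\|u\|_{L^p}\le(p/D)\,b_D$ for $p\ge D$.

Take $\xi=\theta$ and $s^2=D/(2C_0b_D)$. The extended overlap $\lambda^2u^r+s^2u$ satisfies
\[
q_{C_0D}\le\lambda^2(rC_0b_D)^r+s^2C_0b_D\le D,
\]
provided that $C\ge2(rC_0)^r$. Corollary~\ref{cor:FP}-(b) and~\eqref{eq:side} give $G_D[\theta]\le2C_0^2b_D$. By symmetry, $\Corr^2_{\le D}=G_D[\theta]/(n\rho)$, which proves the claim.

For the hypergraph model we compare with Gaussian noise, in the spirit of the binary bound in~\cite{SW22}. Let $Z$ be the vector of edge indicators, $z=\E[Z\mid\theta]$, and $\sigma^2=p_0(1-p_0)$. The assumption on $p_0,p_1$ gives $z_e(1-z_e)\ge\sigma^2$ for every $e$. We may take a polynomial estimator $f$ of $\theta_1$ to be multilinear. Expanding it around $z$ shows that $\E[f(Z)\mid\theta]=f(z)=\E[f(z+\sigma W)\mid\theta]$, and that
\[
\E[f(Z)^2\mid\theta]=\sum_{T}(\partial_Tf(z))^2\prod_{e\in T}z_e(1-z_e)\ge\sum_T(\partial_Tf(z))^2\sigma^{2|T|}=\E[f(z+\sigma W)^2\mid\theta].
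\]
Here $T$ ranges over sets of potential edges. So $f$ has at least as much gain on the input $z+\sigma W$ as on $Z$. That input is an affine image of some of the entries of $\lambda\theta^{\otimes r}+W$, so the Gaussian bound applies.
\end{proof}

\section{Estimation upper bounds}\label{sec:upper}

\subsection{Polynomial estimators}

We need a dimension-free approximation lemma in $L^4$. The use of the lens $\Omega$ for such purposes follows Eskenazis and Ivanisvili~\cite{EI}.

\begin{lemma}\label{lem:approx}
For $\varrho\in(0,1)$ there are $b,C>0$, depending only on $\varrho$, with the following property. For every $\R^N$-valued $g\in L^4$ on standard Gaussian space and every integer $d\ge0$, there is a vector $f$ of polynomials of degree at most $d$ with
\[
\|T_\varrho g-f\|_4\le Ce^{-bd}\|g\|_4.
\]
\end{lemma}

\begin{proof}
The lens $\Omega$ is convex and contains $(-1,1)$. Let $\chi$ be a conformal map from the unit disk onto $\Omega$ with $\chi(0)=0$, and put $w_0=\chi^{-1}(\varrho)$.

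First let $g$ be a real scalar polynomial. By Fact~\ref{fact}-(iii), the $L^4$-valued analytic function $w\mapsto T_{\chi(w)}g$ is bounded by $\|g\|_4$. By Cauchy's estimate, so is each of its Taylor coefficients at $0$. Since $\chi(0)=0$, the $k$-th coefficient is a polynomial of degree at most $k$. Let $\Pi g$ be the real part of the Taylor polynomial of order $d$, evaluated at $w_0$. Then $\Pi$ is linear, $\deg\Pi g\le d$, and
\[
\|T_\varrho g-\Pi g\|_4\le\frac{|w_0|^{d+1}}{1-|w_0|}\|g\|_4.
\]
By density, this extends to all real $g\in L^4$. For vector-valued $g$, apply the bound to $\ip Vg$, where $V$ is an independent standard Gaussian vector. Then average the fourth powers, using $\E\ip Vx^4=3\|x\|^4$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}-(b)]
We keep the notation of Section~\ref{sec:proofa}, and note that $\|\nu\|_2\le2e^{A/2}$. Fix $s\in(0,t)$ and put $s'=(1-\eps)s$. For a level $L$ to be chosen below, define
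\[
\sigma=\frac{\nabla\nu_{s'}}{\nu_{s'}},\qquad g=\sigma\,\one\{\|\sigma\|\le L\},\qquad h(y)=\E[g(B_{s'})\mid B_s=y].
\]
Both $\nu_s(B_s)$ and $\nabla\nu_s(B_s)$ are martingales on $[0,t)$. Therefore
\[
\int\ip{\nabla\nu_s}h\,dQ_s=\int\nu_{s'}\|g\|^2\,dQ_{s'},\qquad\int\nu_s\|h\|^2\,dQ_s\le\int\nu_{s'}\|g\|^2\,dQ_{s'},
\]
where the second relation uses Jensen's inequality. It follows that
\begin{equation}\label{eq:Gh}
\Gamma_s(h)\ge\int\nu_{s'}\|g\|^2\,dQ_{s'}\ge J(s')-\frac1{L^2}\int\nu_{s'}\|\sigma\|^4\,dQ_{s'}.
\end{equation}

For a unit vector $v$ and $0<\tau<t$, we have
\[
\ip v{\nabla\nu_{t-\tau}(y)}=\tau^{-1/2}\,\E[\nu(y+\sqrt\tau W)\ip vW].
\]
Take $v$ in the direction of the gradient at $y$. Cauchy--Schwarz then gives $\|\nabla\nu_s\|_2\le\|\nu\|_2/\sqrt{t-s}$. Next take $\tau=t-s'\ge\eps t$. Jensen's inequality followed by Cauchy--Schwarz gives
\[
\nu_{s'}(y)\|\sigma(y)\|^4\le\tau^{-2}\,\E[\nu(y+\sqrt\tau W)\ip vW^4]\le11\,\tau^{-2}\big(\E\,\nu(y+\sqrt\tau W)^2\big)^{1/2}.
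\]
So the last integral in~\eqref{eq:Gh} is at most $Ce^{A/2}/t^2$.

In standardized coordinates, $h=T_\varrho g$ with $\varrho=\sqrt{1-\eps}$. By Lemma~\ref{lem:approx}, there is $f$ of degree at most $d$ with $\|f-h\|_{L^4(Q_s)}\le CLe^{-bd}$. Since $\|h\|\le L$ pointwise,
\begin{align*}
|\Gamma_s(f)-\Gamma_s(h)|&\le2\|\nabla\nu_s\|_2\|f-h\|_2+\|\nu_s\|_2\|f-h\|_4\|f+h\|_4\\
&\le Ce^{A/2-bd}\Big(\frac L{\sqrt{t-s}}+L^2\Big).
\end{align*}
By Lemma~\ref{lem:transfer}, $G_d(s)\ge\Gamma_s(f)$. Choose $L^2=e^{bd/2}/t$ and integrate over $s\in(0,t)$. Using~\eqref{eq:bruijn}, we obtain
\[
\frac12\int_0^tG_d(s)\,ds\ge\frac12\int_0^tJ((1-\eps)s)\,ds-Ce^{(A-bd)/2}\ge H((1-\eps)t)-Ce^{(A-bd)/2}.
\]
Since $A+1\le cd$, the error term is at most $\frac12e^{-cd}$ when $c$ is small enough. The claim follows from~\eqref{eq:HI}.
\end{proof}

\subsection{The algorithm for transitive priors}

Let $m(z)=\sum_{k\le D}\E\ip zX^k/k!$, viewed as a polynomial on $\mathbb C^N$. Let $B'$ be an independent copy of $B$. For $0\le s\le2t$ and $y\in\R^N$, define
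\[
\Phi_s(y)=\E\Big|m\Big(\frac{y+B_{2t-s}+iB'_{2t}}2\Big)\Big|^2,\qquad f_s=\frac{\nabla\Phi_s}{\Phi_s}.
\]
The function $\Phi_s$ is a polynomial of degree at most $2D$. It is positive, because a nonzero polynomial cannot vanish on a translate of $i\R^N$.

The algorithm draws $s$ uniformly from $[0,2t]$, produces a copy of $Y_s$ from $Y_{2t}$ by~\eqref{eq:degrade}, and outputs $f_s(Y_s)$. Expanding $\Phi_s$ monomial by monomial takes $(N+1)^{O(D)}$ operations.

\begin{proof}[Proof of Theorem~\ref{thm:alg}]
A polynomial $g$ of degree at most $D$ in a standard Gaussian vector satisfies $\E\|\nabla g\|^2\le D\,\E|g|^2$. Apply this in the variable $B'_{2t}$ and use Cauchy--Schwarz. This gives $\|f_s\|\le\sqrt{2D/t}$ everywhere.

We have $(\partial_s+\frac12\Delta)\Phi_s=0$. It\^o's formula for $\log\Phi_s(Y_s)$ then yields the mismatched estimation identity (compare~\cite{Verdu})
\begin{equation}\label{eq:mismatch}
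\E\log\Phi_{2t}(Y_{2t})-\log\Phi_0(0)=\frac12\int_0^{2t}\E\big[2\ip X{f_s(Y_s)}-\|f_s(Y_s)\|^2\big]\,ds.
\end{equation}
The right side is $t$ times the gain of the algorithm.

Let $Z=(B_{2t}+iB'_{2t})/2$. The monomials $Z^\alpha$ are orthogonal, with $\E|Z^\alpha|^2=\alpha!\,t^{|\alpha|}$. Hence
\[
\Phi_0(0)=\E|m(Z)|^2=e^{A_D(t)}.
\]
For fixed $X$ and $Z$, the function $\zeta\mapsto\log|m(tX+\zeta Z)|$ is subharmonic on $\mathbb C$. The law of $Z$ is invariant under multiplication by a complex number of modulus one. Jensen's inequality and the sub-mean value property therefore give
\[
\E\log\Phi_{2t}(Y_{2t})\ge\E\log|m(tX+Z)|^2\ge\E\log|m(tX)|^2.
\]
By transitivity, $\E\ip x{X'}^k=\E[R^k]$ for every $x$ in the support of $\mu$. Thus $m(tX)=e^{A_D(t)}$ almost surely. The left side of~\eqref{eq:mismatch} is therefore at least $2A_D(t)-A_D(t)=A_D(t)$, which proves the first claim.

For the last claim, let $D$ be even and put $t'=eD/q_D$. Then $A_D(t')\ge\log\big((eD)^D/D!\big)\ge D$. So gain $D/t'=q_D/e$ is achievable at SNR $2t'$, and by~\eqref{eq:degrade} at every larger SNR.
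\end{proof}

\end{document}
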